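\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hC}{\widehat{\C}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\co}{\colon}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\post}{post}
\DeclareMathOperator{\re}{Re}

\title[Rigidity and finite cuts of Julia sets]{Quasiconformal rigidity and\\ finite cuts of Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

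\begin{abstract}
We determine which Julia sets $\J(f)\ne\hC$ of postcritically finite rational maps are quasiconformally rigid. If no finite set disconnects $\J(f)$, then every quasisymmetry onto another such Julia set $\J(g)$ is M\"obius, and every quasiregular map $\xi$ of $\hC$ with $\xi^{-1}(\J(g))=\J(f)$ agrees on $\J(f)$ with a rational map. If some finite set disconnects $\J(f)$, then both statements fail. In that case, unless $\J(f)$ is a Jordan curve or an arc, it is quasiconformally equivalent to infinitely many M\"obius inequivalent postcritically finite Julia sets. This extends the theorems of Bonk--Lyubich--Merenkov and Merenkov--Shen from Sierpi\'nski carpets to the largest possible class. We also give a negative answer to a question of Gao, Yang and Zeng.
\end{abstract}

\maketitle

\section{Introduction}
\noindent A \emph{finite cut} of a continuum $X\sub\hC$ is a finite set $Z$ such that $X\setminus Z$ is disconnected. A Sierpi\'nski carpet has no finite cut, while the basilica and the Apollonian gasket have many.

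A rational map $f$ of degree at least 2 is \emph{postcritically finite} if the set $\post(f)=\bigcup_{n\ge1}f^n(\mathrm{crit}(f))$ is finite. We denote its Julia set by $\J(f)$. A \emph{quasisymmetry} between subsets of $\hC$ will mean a quasisymmetric homeomorphism that extends to an orientation preserving homeomorphism of $\hC$. The first part of the next theorem is due to Bonk, Lyubich and Merenkov, and the second to Merenkov and Shen.

\begin{thm}[\cite{BLM,MS}]\label{thm:old}
Suppose that $\J(f)$ and $\J(g)$ are Sierpi\'nski carpets, where $f$ and $g$ are postcritically finite. Then every quasisymmetry $\J(f)\to\J(g)$ is the restriction of a M\"obius transformation. Every quasiregular map $\xi\co\hC\to\hC$ with $\xi^{-1}(\J(g))=\J(f)$ agrees on $\J(f)$ with a rational map.
\end{thm}

Gao, Yang and Zeng \cite{GYZ} recently proved quasisymmetric rigidity for Sierpi\'nski-like carpets, which are certain quotients of carpets, and within the McMullen family. In the other direction, the basilica, the Apollonian gasket and many other finitely ramified Julia sets have non-M\"obius quasisymmetries \cite{LM,LLMM,BF}, and the second part of Theorem~\ref{thm:old} fails for the first two of these \cite[Section 8]{MS}. Luo, Mj and Mukherjee \cite{LMM} describe these phenomena as a rigid regime and a universal regime. Our first main result identifies the rigid regime for all postcritically finite maps. The criterion is purely topological.

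\begin{thm}\label{thm:main1}
Let $f$ be a postcritically finite rational map with $\J(f)\ne\hC$. The following are equivalent.
\begin{itemize}
\item[(a)] $\J(f)$ has no finite cut.
\item[(b)] For every postcritically finite $g$, every quasisymmetry of $\J(f)$ onto $\J(g)$ is the restriction of a M\"obius transformation.
\item[(c)] For every postcritically finite $g$, every quasiregular $\xi\co\hC\to\hC$ with $\xi^{-1}(\J(g))=\J(f)$ agrees on $\J(f)$ with a rational map $\widehat\xi$.
\item[(d)] Statement {\rm(c)} holds for $g=f$.
\end{itemize}
When these hold, the quasisymmetry group of $\J(f)$ is finite, and the map in {\rm(c)} satisfies
\begin{equation}\label{eq:main}
G^{j+1}\circ\widehat\xi=G^j\circ\widehat\xi\circ F
\end{equation}
for some $j\in\N$ and some iterates $F$ of $f$ and $G$ of $g$.
\end{thm}

Condition (a) allows Fatou components to touch, provided that they form no closed chain; see Lemma~\ref{lem:chain}. They may even be linked into a single tree. When there is a closed chain, rigidity fails in a strong way.

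\begin{thm}\label{thm:main2}
Let $f$ be postcritically finite, and suppose that $\J(f)$ is not $\hC$, a Jordan curve, or an arc. Up to M\"obius transformations, the number of postcritically finite Julia sets that are images of $\J(f)$ under quasiconformal maps of $\hC$ is one if $\J(f)$ has no finite cut, and is infinite otherwise.
\end{thm}

In the rigid case the quasiconformal geometry of $\J(f)$ recovers the dynamics among all rational maps. Here $\mu_f$ denotes the measure of maximal entropy.

\begin{cor}\label{cor:all}
Let $f$ satisfy the conditions of Theorem~\ref{thm:main1}. Let $g$ be an arbitrary rational map of degree at least 2, and let $\psi$ be a quasiconformal map of $\hC$ with $\psi(\J(f))=\J(g)$. Then $\psi^{-1}\circ g\circ\psi$ agrees on $\J(f)$ with a postcritically finite rational map $R$ such that $\mu_R=\mu_f$.
\end{cor}

The proof of Theorem~\ref{thm:old} rests on Bonk's uniformization by round carpets \cite{Bo} and Merenkov's rigidity of Schottky maps \cite{Me}. These tools do not apply directly here: if two Fatou components touch and (a) holds, then $\J(f)$ has no quasiconformal round model \cite[Theorem 1.1]{LN}. We prove local rigidity and unique continuation without any uniformization. The basic estimate is a length--area argument of the transboundary kind introduced by Schramm \cite{Sc}. Such estimates were applied to carpets in \cite{Bo}, and were combined with weak tangents by Bonk and Merenkov \cite{BM}. Rescaling symmetries that are close to the identity goes back to Levin \cite{Le} in the conformal case. The passage from local rigidity to rational maps follows \cite{BLM,MS}; see also \cite{GYZ}. Our surgery starts from the idea behind the gasket example of \cite{MS}.

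The paper is organized as follows. Section~\ref{sec:prelim} collects background. Section~\ref{sec:tangent} describes the weak tangents of a Julia set without finite cuts, and Section~\ref{sec:maps} studies their quasiconformal maps. Section~\ref{sec:local} deduces local rigidity and unique continuation. Section~\ref{sec:surgery} contains the surgery. The main results are proved in Section~\ref{sec:main}. Section~\ref{sec:ex} gives two examples, the second of which answers \cite[Problem 1]{GYZ} in the negative.

\section{Quasiregular maps, continua, and Julia sets}\label{sec:prelim}
\noindent A non-constant continuous map $\xi$ on a domain is \emph{$K$-quasiregular} if $\xi\in W^{1,2}_{\rm loc}$ and $\|D\xi\|^2\le K\det D\xi$ almost everywhere. It is \emph{$K$-quasiconformal} if it is also injective. We refer to \cite{AIM} for the following facts. A $K$-quasiconformal map of $\C$ is onto, and is quasisymmetric with a distortion function depending only on $K$. A sequence of $K$-quasiconformal maps $B(0,R_k)\to\C$ with $R_k\to\infty$, normalized at two points, subconverges locally uniformly to a quasiconformal map of $\C$, and the inverses converge as well. By Sto\"ilow's factorization and the extension theorem, a quasiregular map with $\xi(0)=0$ equals $\psi(z)^m$ near $0$, where $\psi$ is a quasiconformal map of $\C$ and $m$ is the \emph{local degree}.

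\begin{lem}\label{lem:glue}
Let $u$ be continuous on an open set $U\sub\C$ and vanish on a relatively closed set $X$. If $u\in W^{1,2}_{\rm loc}(U\setminus X)$ and $\int_{U\setminus X}|Du|^2<\infty$, then $u\in W^{1,2}_{\rm loc}(U)$.
\end{lem}
\begin{proof}
We may assume that $u$ is real. The functions $(u-\eps)^+-(-u-\eps)^+$ vanish near $X$, have bounded energy, and tend uniformly to $u$.
\end{proof}

We use three facts from plane topology \cite[Chapters I and VI]{Wh}.
\begin{itemize}
\item[(T1)] A continuum that is locally connected outside a finite set is locally connected.
\item[(T2)] A locally connected continuum in $\hC$ has only finitely many complementary components of spherical diameter greater than any given $\eps>0$. If it has no cut point, these components are Jordan domains.
\item[(T3)] If $A,B\sub\C$ are compact, $A\cap B$ is finite, $a\in A\setminus B$ and $b\in B\setminus A$, then some Jordan curve separates $a$ from $b$ and meets $A\cup B$ only in points of $A\cap B$.
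\end{itemize}
We also need Ker\'ekj\'art\'o's theorem; see \cite{Ko}.

\begin{thm}\label{thm:ker}
An orientation preserving homeomorphism of $\hC$ whose positive and negative iterates are equicontinuous is conjugate to a rotation. In particular, it is the identity if it fixes three points.
\end{thm}

Let $f$ be postcritically finite with $\J(f)\ne\hC$. The following is standard \cite{Mi,BLM}. The set $\J(f)$ is a locally connected continuum of area zero. Each Fatou component $V$ contains exactly one point that is eventually mapped to a superattracting cycle, its \emph{center}. A Riemann map $\beta_V\co\D\to V$ sending $0$ to the center extends continuously to $\overline\D$. In these \emph{B\"ottcher coordinates}, $f\co V\to f(V)$ is a \emph{monomial} $e^{i\theta}z^d$. The images of closed radii under $\beta_V$ are called \emph{rays}. A ray that lands at a preperiodic point is preperiodic.

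For any rational map $f$ of degree at least 2, $\mu_f$ is the only atomless probability measure with $f^*\mu_f=\deg(f)\mu_f$, and its support is $\J(f)$.

\begin{thm}[\cite{LP}; see also \cite{Ye}]\label{thm:LP}
Let $f,g$ be rational maps of degree at least 2 with a common Julia set that is not $\hC$, a circle, or a circular arc. If both are postcritically finite, then $\mu_f=\mu_g$. Whenever $\mu_f=\mu_g$, there are $k,l\in\N$ with $f^k\circ g^l=f^{2k}$.
\end{thm}

\section{Conformal elevator and weak tangents}\label{sec:tangent}
\noindent Let $f$ be postcritically finite with $J=\J(f)\neq\hC$. After passing to an iterate and conjugating, $\infty$ is a superattracting fixed point. We use the Euclidean metric unless we say otherwise. The conformal elevator \cite[Section 4]{BLM}, \cite[Lemma 4.1]{MS} blows up a small disk centered on $J$ so that its image stays small while the image of the concentric disk of half the radius has definite size. By the theorems of Montel and Hurwitz it can be stated as follows.

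\begin{lem}[\cite{BLM}]\label{lem:elevator}
There are $r_0>0$ and a family $\F$ of non-constant holomorphic maps $\D\to\C$, compact for locally uniform convergence, with the following properties. Each $\Phi\in\F$ has its critical values in $\post(f)$ and satisfies $\diam\Phi(\D)<\diam J$. For all $y\in J$ and $0<r\le r_0$ there is $n\ge0$ such that $z\mapsto f^n(y+rz)$ belongs to $\F$.
\end{lem}

Compactness of $\F$ has three consequences.
\begin{itemize}
\item[(E1)] There is $L$ with $|\Phi'|\le L$ on $\overline B(0,3/4)$ for all $\Phi\in\F$.
\item[(E2)] For $0<a<1/4$ there is $b(a)>0$ such that every path of diameter at least $a$ starting in $\overline B(0,1/2)$ has an initial subpath in $\overline B(0,3/4)$ whose image under each $\Phi\in\F$ has diameter at least $b(a)$. Hence a path of diameter less than $b(a)$ starting at $\Phi(z)$, $|z|\le1/2$, has a lift of diameter less than $a$ starting at $z$.
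\item[(E3)] Let $\Phi_k\to\Phi$ in $\F$, and let $\Delta$ be a sufficiently small disk centered at $p=\Phi(0)$. For large $k$, the component of $\Phi_k^{-1}(\Delta)$ containing $0$ contains a fixed neighborhood of $0$ and is mapped properly onto $\Delta$, with bounded degree and with branching only over $p$. So this map is conformally equivalent to a power map, and $p$ has just one preimage in the component.
\end{itemize}

A \emph{weak tangent} of $J$ is a limit $T\sub\C$ of sets $(J-y_k)/r_k$, where $y_k\in J$ and $r_k\to0$. Here convergence means spherical Hausdorff convergence to $T\cup\{\infty\}$, so $T\cup\{\infty\}$ is a continuum. Every such sequence has a convergent subsequence. By Lemma~\ref{lem:elevator} and Hurwitz's theorem, for all $y\in T$ and $r>0$ there is $\Phi\in\F$ with
$$\Phi^{-1}(J)=\{z\in\D: y+rz\in T\}.$$
We call $\Phi$ a \emph{chart} at $(y,r)$. In particular, $T$ is locally connected, has no isolated points, and has area zero. The components of the complement of a closed subset of $\C$ are its \emph{holes}.

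\emph{Until the end of Section~\ref{sec:local} we assume that $J$ has no finite cut.} By (T2), all Fatou components are then Jordan domains.

\begin{lem}\label{lem:holes}
There is $c>0$ such that the following holds for every weak tangent $T$, and also for $T=J$ if $r\le r_0$.
\begin{itemize}
\item[(i)] If $D$ is a hole, $z\in D$ and $0<r\le\diam D$, then the component of $D\cap B(z,r)$ containing $z$ contains a disk of radius $cr$.
\item[(ii)] If $y\in T$ and $r>0$, then the component of $T\cap B(y,r)$ containing $y$ contains the boundary of a bounded hole that contains a disk of radius $cr$.
\end{itemize}
\end{lem}
\begin{proof}
Put $b=b(1/10)$.

(i) We may assume that there is $y\in T\cap B(z,r/10)$. Normalize $y=0$, $r=1$, and take a chart $\Phi$. By (E2), the Fatou component $V$ containing $\Phi(z)$ has diameter at least $b$. There are finitely many such $V$, and each $\beta_V$ is continuous on $\overline\D$. So there is a uniform $\eta>0$ such that $\Phi(z)$ can be joined in $V$, by a path of diameter less than $b$, to a point at distance at least $\eta$ from $J$. Lift this path from $z$. By (E1), the disk of radius $\min(\eta/L,1/10)$ about the endpoint of the lift misses $T$.

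(ii) The boundary of a Fatou component is nowhere dense in $J$. Otherwise some arc would be open in $J$, and its endpoints would be a finite cut. By (T2), every non-empty open subset of $J$ therefore meets the boundaries of arbitrarily small Fatou components. Cover $J$ by finitely many small path connected open subsets. We obtain $\eta>0$ such that each point of $J$ is joined by a path $\alpha\sub J$ to the boundary of a Fatou component $V\supseteq B(v,\eta)$, with $\diam(\alpha\cup V)<b$.

Normalize as before, and apply this to $\Phi(0)$. Continue $\alpha$ inside $V$ to $v$, and lift from $0$. The lift runs in $T$ to the boundary of a hole $D$ and then enters $D$. By (E2) we have $D\sub B(0,1/5)$, and by (E1) it contains a disk of definite size. Finally, $\partial D$ is connected because $T\cup\{\infty\}$ is a continuum.
\end{proof}

A weak tangent may have a cut point, for instance where two Fatou components touch. The next lemma says that this is the only way in which a finite set can disconnect it.

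\begin{lem}\label{lem:sectors}
A weak tangent $T$ is connected and has at most one cut point. If $W$ is a component of the set of non-cut points of $T$, then $W$ is unbounded, and $W\setminus Z$ is connected for every finite set $Z$.
\end{lem}
\begin{proof}
We first note that
\begin{equation}\label{eq:nobounded}
\text{no non-empty bounded open subset of $T$ has finite boundary in $T$.}
\end{equation}
Indeed, suppose that $O$ is such a set, and rescale so that $\overline O$ lies in the domain of a chart $\Phi$. Since $\Phi$ is open, $\Phi(O)$ is open in $J$ and its boundary in $J$ lies in the finite set $\Phi(\partial O)$. As $\diam\Phi(O)<\diam J$, that set is a finite cut of $J$.

Let $Z\sub T$ be finite and let $u$ be a locally constant function on $T\setminus Z$. Call $z\in Z$ \emph{essential} if $u$ is not constant on any punctured neighborhood of $z$ in $T$. We claim that there is at most one essential point.

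Take charts $\Phi_R$ at $(0,R)$ that converge as $R\to\infty$ along a sequence, and apply (E3) with $\Delta=B(p,\rho)$. We may assume that the degree $m$ is constant. Put $X=\{\zeta\in\D:p+\rho\zeta^m\in J\}$. We obtain conformal embeddings $\psi_R\co\D\to\C$ with $\psi_R^{-1}(T)=X$ and $\psi_R^{-1}(z)\to0$ for each fixed $z\in\C$. Since $0$ has a connected neighborhood in $X$, this shows that $T$ is connected.

Put $Z_R=\psi_R^{-1}(Z)$ and $u_R=u\circ\psi_R$. The circle $S=\{|\zeta|=1/2\}$ meets only finitely many components $X_i$ of $X\setminus\{0\}$, and by \eqref{eq:nobounded} no other component meets $B(0,1/2)$. Each $X_i\cap S$ lies in a compact connected subset of $X_i$. So for large $R$ the function $u_R$ takes a single value $a_i$ on $X_i\cap S$. The set
$$\{\zeta\in X_i\setminus Z_R:\ |\zeta|<1/2,\ u_R(\zeta)\ne a_i\}$$
is open in $X$ and has its boundary in $Z_R\cup\{0\}$. By \eqref{eq:nobounded} it is empty. Hence only $\psi_R(0)$ can be essential, which proves the claim.

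A function $u$ extends locally constantly over its inessential points. So an essential point is a cut point of $T$. Conversely, a cut point is essential for the function that labels the components of its complement. Applying the claim to a pair $(u,u')$ shows that $T$ has at most one cut point. It follows that a locally constant function on $W\setminus Z$ extends to one on $W$, so it is constant. Finally, $W$ is unbounded by \eqref{eq:nobounded}.
\end{proof}

We call such a component $W$ a \emph{sector}. Its closure $\hW$ in $\hC$ is obtained by adding $\infty$ and the cut point of $T$, if there is one. By (T1) and Lemma~\ref{lem:sectors}, $\hW$ is a locally connected continuum without cut points.

\section{Quasiconformal maps of weak tangents}\label{sec:maps}
\noindent Fix a weak tangent $T$. A \emph{symmetry} of $T$ is a quasiconformal map $H$ of $\C$ with $H(T)=T$, extended by $H(\infty)=\infty$. We write $\diam_\sigma$ for spherical diameter. The point of the next lemma is that its constants do not depend on the dilatation of $H$, so it applies to all iterates of a symmetry.

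\begin{lem}\label{lem:curve}
There are constants $N$ and $M$ with the following property. Let $H$ be a symmetry, $x\in\C$, and $0<2s\le t$. Then the annulus $\{s/2<|z-x|<3t/2\}$ contains a closed curve $\gamma$, with non-zero winding number about $x$, such that $H(\gamma\cap T)$ is covered by $N$ sets of spherical diameter at most $M/\sqrt{\log(t/s)}$.
\end{lem}
\begin{proof}
Implicit constants below depend only on $c$. Given a hole $D$, take $z\in D$ of nearly minimal modulus and apply Lemma~\ref{lem:holes}(i) with radius $\min(\diam D,(1+|z|)/2)$. This bounds $(\diam_\sigma D)^2$ by a multiple of the spherical area of $D$. Since $H$ permutes the holes,
\begin{equation}\label{eq:l2}
\sum_D(\diam_\sigma H(D))^2\lesssim1.
\end{equation}

Let $C_r=\partial B(x,r)$. Call $D$ \emph{small at $r$} if it meets $C_r$ and $\diam D\le r/4$. Let $\ell(D)$ be the $dr/r$ measure of the set of $r\in[s,t]$ at which $D$ is small. If $\ell(D)>0$, then $D\sub\{3s/4\le|z-x|\le5t/4\}$ and $\diam D\le\dist(x,D)/3$. Lemma~\ref{lem:holes}(i) gives
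$$\ell(D)^2\le\Big(\frac{\diam D}{\dist(x,D)}\Big)^2\lesssim\int_D\frac{dA}{|z-x|^2}.$$
Thus $\sum\ell(D)^2\lesssim\log(t/s)$. By \eqref{eq:l2} and the Cauchy--Schwarz inequality,
$$\int_s^t\sum_{D\text{ small at }r}\diam_\sigma H(D)\,\frac{dr}r\lesssim\sqrt{\log(t/s)}.$$
For almost every $r$, the set $C_r\cap T$ has length zero and $H$ is absolutely continuous on $C_r$. Fix such an $r\in[s,t]$ for which the sum in the integrand is less than $\delta=M/\sqrt{\log(t/s)}$, where $M$ is a suitable constant. Call an arc of $C_r$ \emph{short} if its image under $H$ has spherical diameter less than $\delta$. Every arc that meets only holes small at $r$ is short.

Let $A=\{r/2<|z-x|<3r/2\}$. Consider the components of $A\setminus T$ that meet $C_r$ and lie in holes that are not small at $r$. Each contains a disk of radius $cr/4$. So we can list them as $O_1,\dots,O_m$ with $m\le N$, for a constant $N\ge1$. If $m=0$, take $\gamma=C_r$. Otherwise, each component of $C_r\setminus\bigcup O_j$ lies in the interior of a short arc with endpoints in $\bigcup O_j$. By compactness, $C_r$ is a concatenation of finitely many short arcs alternating with connecting paths, possibly constant, each contained in one $O_j$.

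Among all closed curves of this form in $A$ with non-zero winding number, let $\gamma$ have the fewest short arcs. If two connecting paths were in the same $O_j$, we could join them in $O_j$ and split $\gamma$ into two curves with fewer short arcs. One of these would have non-zero winding number. So $\gamma$ has at most $N$ short arcs, and they contain $\gamma\cap T$.
\end{proof}

\begin{prop}\label{prop:conv}
Let $W$ be a sector. If a family of symmetries preserving $W$ is not spherically equicontinuous on $\hW$, then it contains a sequence that converges to a constant locally uniformly on $\hW\setminus\{a\}$, for some $a\in\hW$.
\end{prop}
\begin{proof}
Since $\hW$ is locally connected, there are maps $H_n$ in the family and connected sets $E_n\sub\hW$ shrinking to a point $a$ such that $\diam_\sigma H_n(E_n)\ge\delta>0$. Apply Lemma~\ref{lem:curve} in annuli around $a$ that surround $E_n$, shrink to $a$, and have moduli tending to infinity. If $a=\infty$, use large annuli centered at $0$. We get curves $\gamma_n$ that separate $E_n$ from the complements of neighborhoods $U_n$ shrinking to $a$. Along a subsequence, the sets $H_n(\gamma_n\cap T)$ accumulate only on a finite set $Z$. Enlarge $Z$ so that it contains $\hW\setminus W$.

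The connected sets $H_n(E_n)$ all meet a fixed compact set $Q_0\sub W\setminus Z$. By Lemma~\ref{lem:sectors}, any compact subset of $W\setminus Z$ lies in a continuum $Q$ with $Q_0\sub Q\sub W\setminus Z$. For large $n$, the set $H_n^{-1}(Q)$ meets $E_n$ and misses $\gamma_n$, so it lies in $U_n$. Thus $H_n^{-1}\to a$ locally uniformly on $\hW\setminus Z$.

Consequently the images under $H_n$ of a continuum in $\hW\setminus\{a\}$ accumulate only on $Z$, and along a subsequence they tend to a single point. Such continua exhaust $\hW\setminus\{a\}$, and the conclusion follows.
\end{proof}

\begin{prop}\label{prop:three}
Let $h$ be a symmetry preserving a sector $W$. Suppose that $\hW$ contains three disjoint $h$-invariant sets, each of which is a point or the boundary of a bounded hole. Then $h$ is the identity on $W$.
\end{prop}
\begin{proof}
Any given point misses two of the three sets, and these two cannot be contracted to the same constant. By Proposition~\ref{prop:conv}, the iterates $h^n$, $n\in\Z$, are equicontinuous on $\hW$. We now change $h$ outside $\hW$.

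By (T2), the components of $\hC\setminus\hW$ are Jordan domains whose diameters tend to $0$. By equicontinuity, each component $O$ is periodic, say of period $p$, and $h^p|_{\partial O}$ is conjugate to a rotation $\rho$ by a homeomorphism $\theta\co\partial\D\to\partial O$. For $0\le j<p$, extend $h^j\circ\theta$ to a homeomorphism $\theta_j\co\overline\D\to h^j(\overline O)$, and put $\theta_p=\theta_0\circ\rho$. Replace $h$ on $h^j(O)$ by $\theta_{j+1}\circ\theta_j^{-1}$. Doing this for every cycle gives an orientation preserving homeomorphism $\widetilde h$ of $\hC$ that equals $h$ on $\hW$.

The iterates of $\widetilde h$ are equicontinuous on $\hW$ and on each $\overline O$. Given $\eps>0$, for all but finitely many $O$ every iterated image of $O$ has diameter less than $\eps$. Hence the iterates are equicontinuous on $\hC$. Each invariant hole contains a fixed point of $\widetilde h$, so $\widetilde h$ has three fixed points. Theorem~\ref{thm:ker} finishes the proof.
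\end{proof}

\begin{cor}\label{cor:liouville}
If $h$ is a symmetry and $|h(z)-z|$ is bounded on $T$, then $h$ is the identity on $T$.
\end{cor}
\begin{proof}
Let $M$ be the bound and let $W$ be a sector. Since $W$ is unbounded, Lemma~\ref{lem:holes}(ii) gives three bounded holes with disjoint boundaries in $W$, each containing a disk of radius greater than $M$. Let $D$ be one of them. The Jordan curve $h(\partial D)$ winds around the center of that disk, so $h(D)$ meets $D$, and $h(D)=D$. In particular $h(W)=W$, and Proposition~\ref{prop:three} applies.
\end{proof}

\section{Local rigidity and unique continuation}\label{sec:local}
\noindent A \emph{local symmetry} of $J$ is a quasiconformal map $h\co U\to\C$ on a domain $U\sub\C$ with $h^{-1}(J)=J\cap U$. The results of this section replace the theorems on Schottky maps \cite{Me} used in \cite{BLM,MS}.

\begin{thm}\label{thm:discrete}
For every $K\ge1$ there is $\eps>0$ with the following property. Let $y\in J$ and $0<r\le r_0$. If $h$ is a $K$-quasiconformal local symmetry on $B(y,r)$ with $|h(z)-z|\le\eps r$ on $J\cap B(y,r)$, then $h$ is the identity on $J\cap B(y,r/2)$.
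\end{thm}
\begin{proof}
Suppose that $h$ is a counterexample for some $\eps$. Put $R=1/(16\eps)$ and $\delta(z)=|h(z)-z|$, and choose $z_0\in J\cap B(y,r/2)$ with $\delta(z_0)>0$. As long as it is possible, choose $z_{j+1}\in J\cap B(z_j,R\delta(z_j))$ with $\delta(z_{j+1})>2\delta(z_j)$. The numbers $\delta(z_j)$ add up to at most $2\eps r$, so all these disks lie in $B(z_0,r/8)$ and the process stops. We obtain $z\in J$ with $0<\delta(z)\le\eps r$ and $\delta\le2\delta(z)$ on $J\cap B(z,R\delta(z))$.

In the coordinate $w\mapsto(w-z)/\delta(z)$, the map $h$ is defined on $B(0,R)$. It moves $0$ by exactly $1$, and it moves points of the rescaled Julia set by at most $2$. For small $\eps$ that set contains a point of modulus $10$, so $h$ is normalized at two points. If there were counterexamples with $\eps\to0$, a subsequence would converge to a symmetry of a weak tangent $T$ that moves $0\in T$ and has displacement at most $2$ on $T$. This contradicts Corollary~\ref{cor:liouville}.
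\end{proof}

Given two maps, call $x\in J$ a \emph{break point} if they agree at $x$ but not on any neighborhood of $x$ in $J$. The set of break points is relatively closed. It can be non-empty, since a local symmetry may act differently on the two sides of a point where Fatou components touch.

\begin{lem}\label{lem:break}
The break points of a local symmetry $h\co U\to\C$ and the identity do not accumulate in $U$.
\end{lem}
\begin{proof}
Suppose that break points $x_k\ne x$ converge to $x\in U$, which is then a break point too. Rescale about $x$ by $r_k=|x_k-x|$. A subsequence of the rescaled maps converges to a symmetry $H$ of a weak tangent $T$ that fixes $0$ and a point $e\in T$ with $|e|=1$. At least one of these two points, say $a$, is not a cut point. Let $W$ be its sector. Then $H(W)=W$.

If $T$ has a cut point, then $H$ fixes it, as well as $a$ and $\infty$. If not, then $W=T$, and $H$ fixes $0$, $e$ and $\infty$. In both cases $H$ is the identity on $W$ by Proposition~\ref{prop:three}. Choose $\rho>0$ with $T\cap\overline B(a,2\rho)\sub W$. Let $y_k=x$ if $a=0$, and $y_k=x_k$ if $a=e$. The displacement of $h$ on $J\cap B(y_k,\rho r_k)$ is $o(r_k)$. By Theorem~\ref{thm:discrete}, $y_k$ is not a break point for large $k$, a contradiction.
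\end{proof}

To pass from local symmetries to quasiregular maps we must compare local degrees.

\begin{lem}\label{lem:degree}
Let $\xi_1,\xi_2$ be quasiregular near $x\in J$, and suppose that $\xi_1^{-1}(Y)=\xi_2^{-1}(Y)=J$ near $x$ for some set $Y$. If $\xi_1(x_k)=\xi_2(x_k)$ for a sequence $x_k\to x$ with $x_k\ne x$, then $\xi_1$ and $\xi_2$ have the same local degree at $x$.
\end{lem}
\begin{proof}
Assume that $x=\xi_i(x)=0$, and write $\xi_i(z)=\psi_i(z)^{m_i}$ near $0$, where $\psi_i$ is a quasiconformal map of $\C$. For a set $X$ closed near $0$ and an annulus $A=\{r\le|z|\le\Lambda r\}$, count the components of $A\setminus X$ that meet both boundary circles. Let $\kappa(X)$ be the upper limit of this count as $\Lambda\to\infty$ and $\Lambda r\to0$. By Lemma~\ref{lem:holes}(i), $\kappa(J)<\infty$.

The count does not decrease on passing to an essential subannulus. So $\kappa$ is invariant under quasiconformal maps fixing $0$. Since $Y$ contains a non-degenerate continuum through $0$, each component of $A\setminus Y$, for small $A$, has exactly $m$ preimage components under $z^m$. Hence
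$$\kappa(J)=m_1\kappa(Y)=m_2\kappa(Y),$$
and we are done unless $\kappa(J)=0$.

Assume that $\kappa(J)=0$, and use the coordinate $\zeta=\log z$ in a far left half-plane. Call the lifts of Fatou components \emph{cells}. Cells have uniformly bounded width. Each is disjoint from its translates by $2\pi i\Z\setminus\{0\}$, so they have uniformly bounded area. By Lemma~\ref{lem:holes}(i), a cell $D$ has area $\gtrsim\rho^2$ in $B(\zeta,\rho)$ whenever $\zeta\in D$ and $\rho\le\min(1,\diam D)$. It follows that, for a constant $C$,
\begin{equation}\label{eq:cells}
\diam D\le C\qquad\text{and}\qquad(\diam D)^2\le C\,\mathrm{area}(D).
\end{equation}

Lift $\psi_i(z)^{m_i}$ to a quasiconformal map $P_i$ of $\C$, so that $P_i(\zeta+2\pi i)=P_i(\zeta)+2\pi im_i$. Fix $n$, and put $H=(P_2^{-1}\circ P_1)^n$, $a=m_2^n$ and $b=m_1^n$. Then
$$H(\zeta+2\pi ia)=H(\zeta)+2\pi ib,$$
and far to the left $H$ maps cells onto cells. Put $t_k=\log|x_k|$. The $\psi_i$ are quasisymmetric and $\xi_1(x_k)=\xi_2(x_k)$. So $P_2^{-1}\circ P_1$ maps points within a bounded distance of the line $\re\zeta=t_k$ to points within a bounded distance of it, uniformly in $k$. Thus $|\re H-t_k|\le C_n$ on this line.

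Fix a large $k$, and consider the strip $\{t_l\le\re\zeta\le t_k\}$ of width $w\to\infty$. On almost every horizontal segment crossing it, $H$ is absolutely continuous and the lift of $J$ has length zero. For such a segment, $w-2C_n\le\sum\diam H(D)$, where the sum is over the cells that it meets. Integrating over a period gives
$$2\pi a(w-2C_n)\le\sum\diam D\,\diam H(D).$$
Now the sum is over the cells that meet the strip, modulo translation by $2\pi ia$. Their images are distinct modulo $2\pi ib$, and lie in a strip of width $w+2C_n+2C$. By \eqref{eq:cells} and the Cauchy--Schwarz inequality, the sum is at most $2\pi C\sqrt{ab}\,(w+2C_n+2C)$. Letting $w\to\infty$ gives $m_2^n\le C^2m_1^n$. Since $C$ does not depend on $n$, we get $m_2\le m_1$. By symmetry, $m_1=m_2$.
\end{proof}

\begin{thm}\label{thm:unique}
Let $\xi_1,\xi_2\co\hC\to\hC$ be quasiregular, with $\xi_1^{-1}(Y)=\xi_2^{-1}(Y)=J$ for some set $Y$. If they agree on a non-empty open subset of $J$, then they agree on $J$.
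\end{thm}
\begin{proof}
Suppose that their break points accumulate at $x$. In the notation of the last proof, $m_1=m_2=m$. The maps $h_\omega=\psi_2^{-1}\circ(\omega\psi_1)$ with $\omega^m=1$ are local symmetries near $x$, and $\xi_1(z)=\xi_2(z)$ exactly when some $h_\omega$ fixes $z$. So each break point near $x$ is a break point of some $h_\omega$ and the identity. This contradicts Lemma~\ref{lem:break}.

Hence the set $Z$ of break points is finite. The maps agree on a non-empty subset of $J\setminus Z$ that is both open and closed in $J\setminus Z$. Since $J\setminus Z$ is connected, they agree on $J$.
\end{proof}

\section{Surgery along a finite cut}\label{sec:surgery}
\noindent In this section $f$ is any postcritically finite map with $J=\J(f)\ne\hC$. We freely replace $f$ by an iterate, and assume that all periodic Fatou components are fixed. A \emph{closed chain} is a Jordan curve that is a union of finitely many rays. Both of its sides meet $J$, because the maps $\beta_V$ are not constant on any arc.

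\begin{lem}\label{lem:chain}
The set $J$ has a finite cut if and only if there is a closed chain. In that case there is a closed chain all of whose rays are strictly preperiodic.
\end{lem}
\begin{proof}
A closed chain meets $J$ in a finite cut. Conversely, given a finite cut, (T3) yields a Jordan curve that separates two points $a,b\in J$ and meets $J$ in a finite set. It consists of finitely many crosscuts of Fatou components. In B\"ottcher coordinates, deform each crosscut to two radii, keeping its ends fixed. We get a loop made of rays that is essential in $\hC\setminus\{a,b\}$. Distinct rays meet only at their ends, so these rays form a finite graph with a cycle. That cycle is a closed chain.

Next we show that two rays $R,R'$ with a common landing point $x$ can be approximated, in their own Fatou components, by preperiodic rays with a common landing point. We may assume that $x$ is not preperiodic. All cycles in $J$ are repelling, so the orbit of $x$ has a limit point $y\notin\post(f)$. Choose $n_j\to\infty$ such that $f^{n_j}(x)\to y$ and the angles of $f^{n_j}(R)$ and $f^{n_j}(R')$ converge to $s,s'\in\partial\D$. These rays eventually belong to fixed components $V,V'$. Let $B$ be a disk about $y$ whose closure misses $\post(f)$. Let $\Sigma,\Sigma'$ be small closed round neighborhoods of $s,s'$ in $\overline\D$ that are mapped into $B$ by $\beta_V,\beta_{V'}$.

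Fix a large $n=n_i$, and let $N=n_j\to\infty$. The branch $\varphi$ of $f^{n-N}$ on $B$ with $\varphi(f^N(x))=f^n(x)$ has image shrinking to $f^n(x)$, so it has a unique fixed point $y'$. By uniqueness of lifts, $\varphi\circ\beta_V=\beta_V\circ\theta$ on $\Sigma$, where $\theta$ is an inverse branch of a monomial. The image of $\theta$ shrinks to the angle of $f^n(R)$. Hence $\theta$ has a fixed point on $\partial\D$ near that angle, and it gives a periodic ray landing at $y'$. The same holds for $R'$. Pull these two rays back by the branch of $f^{-n}$ on $B$ that sends $f^n(x)$ to $x$. This gives the required approximation.

A small perturbation of this kind at each landing point turns a closed chain into a closed chain $\gamma$ of preperiodic rays. Suppose that $\gamma$ contains a periodic ray. Then it passes through a fixed center. In the graph $f^{-k}(\gamma)$ all vertices have valence at least 2, and the valence of that center tends to infinity with $k$. So the first Betti number of the graph tends to infinity. Its periodic rays all lie in the finite forward orbit of the rays of $\gamma$. For large $k$, a cycle remains after they are deleted.
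\end{proof}

Let $\gamma$ be a closed chain of strictly preperiodic rays, with sides $S_1$ and $S_2$. After passing to an iterate, $f$ maps every ray of $\gamma$ to a fixed ray. Put $d=\deg f$.

\begin{prop}\label{prop:surgery}
For every $m\ge2$ there is a quasiregular map $\xi_m$ of $\hC$ with $\xi_m^{-1}(J)=J$ such that
$$\xi_m=f\ \text{ on } J\cap S_1,\qquad \xi_m=f^m\ \text{ on } J\cap S_2.$$
There is a quasiconformal map $\psi_m$ of $\hC$ such that $g_m=\psi_m\circ\xi_m\circ\psi_m^{-1}$ is a postcritically finite rational map with $\J(g_m)=\psi_m(J)$. Its degree is
\begin{equation}\label{eq:deg}
D_m=d\,\mu_f(S_1)+d^m\mu_f(S_2).
\end{equation}
\end{prop}
\begin{proof}
Outside the finitely many Fatou components that $\gamma$ crosses, define $\xi_m=f$ on $\overline{S_1}$ and $\xi_m=f^m$ on $\overline{S_2}$. The definitions agree on $J\cap\gamma$. Let $V$ be a component crossed by $\gamma$. Then $f(V)=f^m(V)$ is fixed. In B\"ottcher coordinates, the two rays of $\gamma$ in $V$ divide $\partial\D$ into two arcs, on which $\xi_m$ is given by two monomials. These agree at the endpoints $e_1,e_2$, and so define a piecewise affine, orientation preserving covering $\theta$ of the circle. If $V$ is not fixed, extend $\theta$ by $r\zeta\mapsto r\theta(\zeta)$. This extension is quasiregular, as in \cite[Section 8]{MS}.

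Suppose that $V$ is fixed. Then $\theta$ is expanding, so an orientation preserving homeomorphism $\chi$ conjugates it to $z^k$ for some $k\ge2$. We claim that $\chi$ is quasisymmetric. The points $\theta(e_i)$ are fixed, and lie at a distance greater than some $\delta>0$ from $\{e_1,e_2\}$. Iterate a short arc for as long as its length is at most $\delta$. At most one of the images meets $\{e_1,e_2\}$, because all later images contain some $\theta(e_i)$. So the arc reaches a definite size with bounded distortion. The images of its two halves have definite size, and so do their images under $\chi$. Since $z^k$ preserves ratios of lengths, the claim follows. Extend $\chi$ to a quasiconformal map of $\D$ fixing $0$, and extend $\theta$ by $\chi^{-1}(\chi(z)^k)$.

The resulting map $\xi_m$ is continuous, satisfies $\xi_m^{-1}(J)=J$, and is quasiregular with bounded valence off $J$. Near a point of $J\setminus\gamma$, apply Lemma~\ref{lem:glue} to $\xi_m-f$ or $\xi_m-f^m$. Since $J$ has area zero, $\xi_m$ is quasiregular off the finite set $J\cap\gamma$, which is removable.

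On each fixed Fatou component, $\xi_m$ preserves a conformal structure of bounded dilatation. Pull these structures back by the iterates of $\xi_m$. Before reaching a fixed component, an orbit visits at most one component on which $\xi_m$ is not holomorphic. So we get an invariant structure of bounded dilatation, and the measurable Riemann mapping theorem gives $\psi_m$ with $g_m$ rational. Integrating the number of $\xi_m$-preimages of a point against $\mu_f$ gives \eqref{eq:deg}.

Each critical point of $\xi_m$ is a center, a critical point of $f^m$, or a point of $J\cap\gamma$. Its $\xi_m$-orbit lies in its $f$-orbit, which is finite. So $g_m$ is postcritically finite. Every $\xi_m$-orbit in the dense open set $\hC\setminus J$ converges to a fixed center, while orbits in $J$ stay in $J$. Hence $\J(g_m)=\psi_m(J)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main1} and~\ref{thm:main2}}\label{sec:main}
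\noindent We need an extension lemma. For carpets it is contained in \cite{Bo,BLM}.

\begin{lem}\label{lem:ext}
Let $f,g$ be postcritically finite, and suppose that $\J(f)\ne\hC$ has no finite cut. Then every quasisymmetry $\xi\co\J(f)\to\J(g)$ extends to a quasiconformal map of $\hC$.
\end{lem}
\begin{proof}
First, the boundaries of the Fatou components of $f$ are uniform quasicircles. Otherwise there are $x_k,y_k\in\partial V_k$ and $r_k\le r_0$ such that $|x_k-y_k|=o(r_k)$ and both arcs of $\partial V_k$ between these points have diameter at least $r_k$. Choose $\Phi_k(z)=f^{n_k}(x_k+r_kz)$ in $\F$, converging to $\Phi$. By (E2) and (T2), we may assume that $V=f^{n_k}(V_k)$ does not depend on $k$. The images of $x_k$ and $y_k$ are joined to $\Phi(0)$ by arcs of $\partial V$ whose diameters tend to $0$. Lift these arcs to $\partial V_k$. The lifts have diameter $o(r_k)$ by (E2), and end at the same point by (E3). This is a contradiction. The same argument applies to $g$, since $\J(g)$ is homeomorphic to $\J(f)$.

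Normalize so that $\infty$ lies in both Fatou sets and is fixed by a homeomorphic extension of $\xi$. By the Beurling--Ahlfors theorem, each $\xi|_{\partial V}$ extends to a quasiconformal map of $\C$ with uniformly bounded dilatation. Using this extension in $V$, for every $V$, we get a homeomorphism $H$ of $\hC$.

For a map $u$, let $L_u(x,r)$ be the supremum of $|u(z)-u(x)|$ over the points $z$ of its domain with $|z-x|\le r$. Let $x\in\J(f)$, $z\in V$ and $|z-x|\le r$, with $r$ small. Choose $z'\in\partial V\cap[x,z]$, and then $z''\in\partial V$ with $|z''-z'|=|z-z'|/3$. Since $|H(z)-H(z')|\lesssim|\xi(z'')-\xi(z')|$, we get $L_H(x,r)\lesssim L_\xi(x,2r)$. The same estimate holds for the inverses. As $\xi^{-1}$ is quasisymmetric, $H(B(x,r))$ therefore contains a disk about $\xi(x)$ of radius $\gtrsim L_\xi(x,2r)$. So $H$ has uniformly bounded linear dilatation at all points, and is quasiconformal.
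\end{proof}

\subsection{Proof of Theorem~\ref{thm:main1}}
Write $J=\J(f)$. Suppose that $J$ has a finite cut. The map $\xi_2$ of Proposition~\ref{prop:surgery} agrees with each of $f$ and $f^2$ on an infinite subset of $J$, so it does not agree on $J$ with a rational map. Consequently $\psi_2$ does not agree on $J$ with a M\"obius transformation. Thus (b) and (d) each imply (a). Clearly (c) implies (d). By Lemma~\ref{lem:ext}, (a) and (c) together imply (b), because the map $\widehat\xi$ constructed below has the degree of $\xi$. It remains to assume (a) and prove (c) and the last assertions. We follow the scheme of \cite{BLM,MS}.

\smallskip
\emph{The functional equation.} Let $\xi$ be as in (c). Then $\J(g)\ne\hC$. It has no finite cut, since the preimage of one would be a finite cut of $J$. Normalize $f$ and $g$ as in Section~\ref{sec:tangent}. After passing to an iterate, $f$ has a repelling fixed point $p$ near which $\xi$ is injective. Let $\varphi\co U\to U$ be the branch of $f^{-1}$ fixing $p$, on a small linearizing disk $U$. Put $r_k=2\diam\xi(\varphi^k(U))$. The maps $u_k=(\xi\circ\varphi^k-\xi(p))/r_k$ are uniformly quasisymmetric and their images have diameter $1/2$. Lemma~\ref{lem:elevator}, applied to $g$, gives maps $\Phi_k(z)=g^{m_k}(\xi(p)+r_kz)$. Along a subsequence, $u_k$ converges to a quasiconformal map $u$, and $\Phi_k$ converges to a non-constant map $\Phi$. Put
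$$h_k=\Phi_k\circ u_k=g^{m_k}\circ\xi\circ\varphi^k.$$

Choose $y\in J\cap U$ with $\Phi'(u(y))\ne0$. On a fixed disk about $y$, the maps $h_l^{-1}\circ h_k$ are local symmetries of $J$ with bounded dilatation, and they tend to the identity as $k,l\to\infty$ along the subsequence. By Theorem~\ref{thm:discrete}, there are $k<l$ with $h_k=h_l$ on a neighborhood of $y$ in $J$. Hence
$$g^{m_l}\circ\xi=g^{m_k}\circ\xi\circ f^{l-k}$$
on a non-empty open subset of $J$. By Theorem~\ref{thm:unique} this holds on $J$. Counting the preimages of a generic point of $\J(g)$ gives $m_l>m_k$. Put $F=f^{l-k}$ and $G=g^{m_l-m_k}$. For large $j$, the map $\eta=G^j\circ\xi$ satisfies
\begin{equation}\label{eq:semi}
G\circ\eta=\eta\circ F\quad\text{on }J.
\end{equation}

\emph{The rational extension.} The maps $\xi$ and $\eta$ send each Fatou component $V$ of $f$ properly onto a Fatou component of $g$. All these components are Jordan domains, and are determined by their boundaries. In B\"ottcher coordinates we obtain orientation preserving circle coverings $\xi_V$ and $\eta_V$.

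Suppose that $V$ is periodic. By \eqref{eq:semi}, so is $\eta(V)$. Let $\alpha\co\R\to\R$ be a lift of $\eta_V$, with $\alpha(t+1)=\alpha(t)+n$. An iterate of \eqref{eq:semi} reads $\alpha(qt+t_0)=q'\alpha(t)+t_1$, where $q\ge2$. Comparing degrees gives $q'=q$. So the oscillation of the periodic function $\alpha(t)-nt$ equals $q$ times itself. It vanishes, and $\eta_V$ is a monomial. For an arbitrary $V$, the component $F^i(V)$ is periodic for some $i$, and $G^{i+j}\circ\xi=\eta\circ F^i$ on $\partial V$. Thus a power of $\xi_V$ is a monomial, and by continuity so is $\xi_V$.

Define $\widehat\xi=\xi$ on $J$, and define $\widehat\xi$ in each $V$ by the monomial $\xi_V$. This map is continuous by (T2). Off $J$ it is holomorphic, with valence at most $\deg\xi$, so it has finite energy near $J$. Lemma~\ref{lem:glue}, applied to $\widehat\xi-\xi$, gives $\widehat\xi\in W^{1,2}_{\rm loc}$ near $J$. Since $J$ has area zero, $\widehat\xi$ is holomorphic by Weyl's lemma. So it is rational, of degree $\deg\xi$, and \eqref{eq:semi} gives \eqref{eq:main}.

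\smallskip
\emph{Finiteness.} By \eqref{eq:main}, the normalized pullback $\nu$ of $\mu_g$ under $G^j\circ\widehat\xi$ satisfies $F^*\nu=\deg(F)\nu$. Hence $\nu=\mu_f$, that is,
\begin{equation}\label{eq:measure}
\widehat\xi^{\,*}\mu_g=\deg(\widehat\xi)\,\mu_f.
\end{equation}
The quasisymmetries of $J$ are therefore exactly the M\"obius transformations that preserve $\mu_f$. This group is compact because $\mu_f$ has no atoms. It is discrete by Theorem~\ref{thm:discrete}, so it is finite.
\qed

\subsection{Proof of Theorem~\ref{thm:main2}}
If there is no finite cut, apply Theorem~\ref{thm:main1}. Otherwise, consider the maps $g_m$ of Proposition~\ref{prop:surgery}. By Theorem~\ref{thm:LP}, if $\J(g_m)$ and $\J(g_n)$ are M\"obius equivalent, then $D_m$ and $D_n$ have a common power. So it suffices to show that infinitely many primes divide the numbers $D_m$.

The numbers $\mu_f(S_i)$ are positive and add up to 1, so they are rational by \eqref{eq:deg}. Thus a fixed multiple of $D_m$ equals $ad^m+b$ with $a,b\in\N$. Suppose that only finitely many primes $p$ divide these integers, and let $v_p$ be the $p$-adic valuation. If $p\mid d$, then $v_p(ad^m+b)=v_p(b)$ for large $m$. If $p\nmid d$, then $v_p(ad^m+b)=v_p(a+b)$ whenever $m$ is sufficiently divisible. So $ad^m+b$ is bounded along a sequence $m\to\infty$, which is absurd.
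\qed

\subsection{Proof of Corollary~\ref{cor:all}}
The map $\psi^{-1}\circ g\circ\psi$ is quasiregular, and $\J(f)$ is completely invariant under it. By Theorem~\ref{thm:main1} it agrees on $\J(f)$ with a rational map $R$, and $\mu_R=\mu_f$ by \eqref{eq:measure}. Theorem~\ref{thm:LP} gives $f^k\circ R^l=f^{2k}$, and so $f^k\circ R^{ln}=f^{k(n+1)}$ for all $n$. A critical point of $R^l$ is critical for $f^{2k}$, so it has a finite $f$-orbit. By the last identity its $R$-orbit is finite.
\qed

\section{Examples of other topological types}\label{sec:ex}
\noindent Following \cite{GYZ}, call a Julia set a \emph{cluster} if any two Fatou components can be joined by a curve that meets it in a countable set. Problem 1 of \cite{GYZ} asks whether all quasisymmetric self-maps of a postcritically finite Julia set, other than $\hC$, are M\"obius when it is not a cluster. The first example shows that condition (a) holds for some clusters, which are very far from carpets. The second shows that the answer to the problem is negative.

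\begin{ex}[A rigid cluster]
Let $P$ be the Misiurewicz quadratic polynomial of external angle $1/8$. It lies in the $1/4$-limb of the Mandelbrot set. By \cite{Ta,Sh}, its topological mating with $z^2-1$ is conjugate to a postcritically finite rational map $f$.

The Hubbard tree of $P$ is a star centered at the fixed point $\alpha$, with four ends of angles $1/8,1/4,1/2,0$. Every orbit in the tree either lands on the fixed point of angle $0$ or visits the closed first leg infinitely often. A point at which two external rays land eventually enters the tree. So each of its angles returns infinitely often, under doubling, to $\{0\}\cup[1/15,2/15]$. On the other hand, an angle of a boundary point of a bounded Fatou component of $z^2-1$ eventually stays in $[1/6,5/6]$, and so does its negative. Hence the mating identifies no two such boundary points.

The Fatou components of $f$ therefore touch exactly as the bounded components of the basilica do. They form a single tree, so $\J(f)$ is a cluster and there is no closed chain. By Lemma~\ref{lem:chain}, all the conclusions of Theorem~\ref{thm:main1} hold for $f$.
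\end{ex}

\begin{ex}[A non-cluster with a non-M\"obius symmetry]
Let $b=0.972\ldots$ be the largest real root of $16b^9(1-b^3)=1$. Put $s=(2b)^{-1/2}$ and $v=2s^4=s^2/b$, so that $v<s<b$. Let
$$f(z)=z^4+s^8/z^4,\qquad \iota(z)=s^2/z.$$
Then $f\circ\iota=f$, the finite critical values are $\pm v$, and $f(\pm v)=f(b)=b$. So $f$ is postcritically finite. The Fatou component $V_\infty$ of $\infty$ contains $(b,\infty)$, and the distinct component $V_0=\iota(V_\infty)$ contains $(-v,v)$. By symmetry, $[-v,v]$ is a union of two preperiodic rays. Its preimage, the circle $\gamma=\{|z|=s\}$, is a closed chain of strictly preperiodic rays, and $\iota$ exchanges its sides.

We check that $\J(f)$ is not a cluster. Since $V_\infty\sub\{|z|>s\}$ and $v<s$, the set $f(\gamma)$ misses $\overline{V_\infty}$. So $\gamma$ misses $\overline{V_0}\cup\overline{V_\infty}$. Let $A$ be the complementary component of this union that contains $\gamma$. It is an annulus without critical values, and $f^{-1}(A)$ consists of two disjoint essential subannuli of $A$. Thus $f^{-k}(A)$ consists of $2^k$ such annuli. Each of the uncountably many nested sequences of their closures has an intersection that lies in $\J(f)$ and meets every curve from $V_0$ to $V_\infty$. A point lies in at most two of the closures at each level. So every such curve meets $\J(f)$ in an uncountable set.

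Now apply Proposition~\ref{prop:surgery} to $\gamma$ and a suitable iterate of $f$, of degree $d$. The set $\J(g_m)=\psi_m(\J(f))$ is not a cluster. It has the quasisymmetry $\psi_m\circ\iota\circ\psi_m^{-1}$, which exchanges $\psi_m(S_1)$ and $\psi_m(S_2)$. A point of $\J(g_m)$ has at most $d$ preimages in $\psi_m(S_1)$, so
$$\mu_{g_m}(\psi_m(S_1))\le d/D_m<1/2$$
for large $m$. By Theorem~\ref{thm:LP}, a M\"obius transformation that preserves $\J(g_m)$ preserves $\mu_{g_m}$. Hence this quasisymmetry is not M\"obius.
\end{ex}

All quasisymmetric self-maps of the McMullen Julia set $\J(f)$ in the last example are M\"obius \cite{GYZ}. Thus rigidity for self-maps alone is not a quasiconformally invariant property, and one cannot restrict to $g=f$ in Theorem~\ref{thm:main1}(b).

\end{document}
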